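\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Universal Families of Polynomial Size for Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In expectation, a uniformly random set attains a quarter of the maximum of any nonnegative submodular function. Chekuri, Ueltzen and Vondr\'ak asked whether one fixed family of polynomially many subsets of $[n]$ can attain a constant fraction of the maximum of every such function. We prove that it can. Specifically:
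\begin{itemize}
\item There is an explicit family of $n^{O(\eps^{-2}\log(1/\eps))}$ sets that contains a $(1/4-\eps)$-approximate maximizer of every nonnegative submodular function. For symmetric functions the factor is $1/2-2\eps$. The constants $1/4$ and $1/2$ are optimal. A constant factor is already possible with $n^{\gamma}$ sets for any fixed $\gamma>0$.
\item There is an explicit multiset of $n^{O(\eps^{-4}\log(1/\eps))}$ sets on which every submodular function with range $[0,1]$ has average within $\eps$ of its mean over the whole cube.
\end{itemize}
The best factor known for polynomial size was $\Omega(\log\log n/\log n)$, and the known constant-factor families had size $2^{n^{\Omega(1)}}$. The proofs use Gaussian comparison and, in one application, the fact, central to Feldman and Vondr\'ak's work on spectral concentration, that the second-degree influences of a submodular function add up without cancellation. As applications we determine the factor guaranteed by pairwise independence for symmetric functions, and give a deterministic $(1/2-\eps)$-approximation for unconstrained submodular maximization in $O(1/\eps)$ rounds of polynomially many queries.
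\end{abstract}

\section{Introduction}

Maximizing a nonnegative submodular function $f:2^{[n]}\to\R_+$ is a common generalization of the maximum cut problems in graphs, directed graphs and hypergraphs. The simplest algorithm for it does not look at $f$ at all. Feige, Mirrokni and Vondr\'ak \cite{FMV} showed that a uniformly random set has expected value at least $\frac14\max f$, and at least $\frac12\max f$ if $f$ is symmetric. For graphs this algorithm is easy to derandomize, since a cut function has degree two and a pairwise independent sample space preserves its mean.

We study whether it can be derandomized for all submodular functions at once. Call $\cF\subseteq 2^{[n]}$ a \emph{universal family with factor $\alpha$} if
\[
\max_{S\in\cF}f(S)\ \ge\ \alpha\max_{S\subseteq[n]}f(S)\qquad\text{for every submodular } f:2^{[n]}\to\R_+ .
\]
Such a family is a deterministic algorithm that makes one round of value queries and returns the best set it has seen. Chekuri, Ueltzen and Vondr\'ak \cite{CUV} asked whether there is a universal family of polynomial size with a constant factor. They report that the question had been raised at workshops for years.

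They obtained factor $\Omega(1/\log n)$ with $O(\log n)$ sets, factor $\Omega(\log\log n/\log n)$ with $n^{o(1)}$ sets, and factor $\gamma/4$ with roughly $2^{n^\gamma}$ sets. They also showed why the standard tools fall short. There are pairwise independent, and even $k$-wise independent, sample spaces whose factor is $O(1/\sqrt{\log n})$. A union bound works for any subclass whose members have descriptions of polynomial length, but general submodular functions have no such descriptions. Thus even the existence of a good family was open.

\subsection{Our Results}

We answer the question affirmatively, with the optimal constant. Label the elements of $[n]$ by codewords $c_1,\dots,c_n\in\{-1,1\}^d$ of a good binary code of length $d=O(\log n)$. Our family consists of the halfspaces of small integer weight:
\begin{equation}\label{eq:family}
\cF_s=\{H_z: z\in\Z^d,\ \|z\|_1\le s\},\qquad H_z=\{i\in[n]:\ip{c_i}{z}>0\}.
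\end{equation}
Varying the code and $s$ gives the following bounds, which Figure~\ref{fig:table} compares with earlier ones.
\begin{itemize}
\item There is a universal family of size $n^{O(\eps^{-2}\log(1/\eps))}$ with factor $1/4-\eps$. On symmetric functions its factor is $1/2-2\eps$ (Theorem~\ref{thm:main}). No family of size $2^{o(n)}$ improves on the constants $1/4$ and $1/2$ \cite{FMV}.
\item For every odd $s\le\log n$ there is a universal family of size $O((\log n)/s)^s$ with factor $\Omega(\sqrt{s/\log n})$ (Theorem~\ref{thm:small}).
\end{itemize}

\begin{figure}[ht]
\centering
\begin{tabular}{||l||c|c||}\hline
Size of the family & factor in \cite{CUV} & factor here\\ \hline\hline
$O(\log n)$ & $\Omega(1/\log n)$ & $\Omega(1/\sqrt{\log n})$\\ \hline
$n^\gamma$, for fixed $\gamma>0$ & $\Omega(\log\log n/\log n)$ & a positive constant\\ \hline
polynomial & $\Omega(\log\log n/\log n)$ & $1/4-\eps$\\ \hline
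\end{tabular}
\caption{Universal families for nonnegative submodular functions.}\label{fig:table}
\end{figure}

A refinement of the argument controls the mean of $f$ from both sides. It gives a pseudorandom generator for submodular functions with seed length $O(\log n)$ at constant error.

\begin{theorem}\label{thm:prg}
For $\eps\in(0,1/4]$ there is a multiset $\cD$ of $n^{O(\eps^{-4}\log(1/\eps))}$ subsets of $[n]$ such that every submodular $f:2^{[n]}\to[0,1]$ satisfies
\[
\Big|\E_{S\sim\cD}f(S)-2^{-n}\sum_{S\subseteq[n]}f(S)\Big|\le\eps .
\]
It can be constructed deterministically in time $n^{O(\eps^{-4}\log(1/\eps))}$.
\end{theorem}

Independent sampling does not produce such a multiset. With high probability, even $e^{n/500}$ independent random sets have error greater than $1/20$ (Theorem~\ref{thm:random}).

\paragraph{Our techniques:}
Feldman and Vondr\'ak \cite{FV} control the Fourier tail of a submodular function through its second-degree influences, which are the norms of the mixed derivatives $\partial_{ij}f$. Their key observation \cite[Lemma 4.1]{FV} is that these derivatives all have the same sign. The $\ell_1$ norm of each is therefore an expectation, and a sum of many such norms collapses to a first-order quantity.

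We use a sum of this kind to estimate gradients (Lemma~\ref{lem:gradient}). The same sign condition underlies Slepian's inequality, which we apply to dependence between coordinates. Suppose that a random set is obtained by thresholding a Gaussian vector. When the covariances change, the mean of $f$ changes by a weighted sum of second-degree influences, and the weights are the changes in the covariances. Because the influences have one sign, it is enough to control the covariance matrix \emph{entry by entry}. The worst case is that all entries increase together. This amounts to a common random shift of the thresholds, whose effect is of first order and does not depend on $n$. A matrix of rank $O(\log n)$ can be entrywise close to the identity, so $O(\log n)$ Gaussians suffice.

The resulting sets are halfspaces, but there can be $n^{\Theta(\log n)}$ of them. To reach polynomial size we must round each Gaussian to $O(1)$ bits on average. Such coarse rounding moves some of the $n$ coordinates by a large amount, so a continuity argument does not apply. We round without bias and use the convexity of the Lov\'asz extension, which needs information only about one coordinate at a time. For Theorem~\ref{thm:prg} we also run this step in reverse, by coupling the rounded vector with a slightly wider Gaussian.

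\paragraph{Applications:}
A random set is \emph{uniformly pairwise independent} if its trace on every pair of elements is uniformly distributed. We show that the example of \cite{CUV} is the worst possible, up to a constant.

\begin{theorem}\label{thm:pairwise}
If $S$ is uniformly pairwise independent and $f$ is nonnegative and submodular, then
$\E[f(S)+f([n]\setminus S)]=\Omega(\max f/\sqrt{\log n})$.
\end{theorem}

By \cite[Theorem 1.4]{CUV}, for infinitely many $n$ there are a nonzero symmetric $f$ and a uniformly pairwise independent $S$ with $f(S)=O(\max f/\sqrt{\log n})$ always. So Theorem~\ref{thm:pairwise} is tight. Next, with a constant number of rounds we reach the factor $1/2$, which is optimal for subexponentially many value queries \cite{FMV}.

\begin{theorem}\label{thm:rounds}
For $\eps\in(0,1/4]$ there is a deterministic algorithm that, given a value oracle for a nonnegative submodular $f$, finds a set of value at least $(1/2-\eps)\max f$. It makes $n^{\mathrm{poly}(1/\eps)}$ queries in $O(1/\eps)$ rounds.
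\end{theorem}

We do not claim that the dependence of the exponents on $\eps$ is optimal. We also do not determine whether a constant factor is possible with $n^{o(1)}$ sets.

\paragraph{Organization:}
Section~\ref{sec:prelims} collects notation and standard facts. The universal families are analyzed in Section~\ref{sec:universal} and the generator in Section~\ref{sec:prg}. Section~\ref{sec:apps} contains the two applications, and Section~\ref{sec:lower} the lower bounds.

\subsection{Related Work}

The closest work is \cite{CUV}, discussed above. Its positive results come from an induction over partitions that separate all pairs of elements, and the loss grows linearly with the number of partitions. The polynomial approximations of \cite{FV} do not by themselves give universal families, since approximation in $\ell_2$ says nothing about the values on polynomially many sets.

Buchbinder, Feldman, Naor and Schwartz \cite{BFNS} attained the factor $1/2$ with the randomized double greedy algorithm. Buchbinder and Feldman \cite{BF} made it deterministic. Both algorithms process the elements one at a time. Randomized $(1/2-\eps)$-approximations in a constant number of rounds were found by Chen, Feldman and Karbasi \cite{CFK} and by Ene, Nguyen and Vladu \cite{ENV}. The outer loop in Theorem~\ref{thm:rounds} follows \cite{CFK}. The new part is the deterministic estimation of values and gradients.

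Our Gaussian comparison (Lemma~\ref{lem:compare}) is a known form of Slepian's inequality \cite{Slepian,Muller}, and thresholding a Gaussian vector is the hyperplane rounding of Goemans and Williamson \cite{GW}. The sampling step in Lemma~\ref{lem:sample} is Maurey's empirical method \cite{Pisier}. The nearest precedent for the overall plan is Meka's deterministic algorithm for the supremum of a Gaussian process \cite{Meka}. It reduces the dimension using Slepian's inequality and then discretizes by a convex comparison. There the dimension is logarithmic in the number of linear forms being maximized. The Lov\'asz extension is a maximum of up to $n!$ linear forms, and it is submodularity that lets us preserve only the $n$ coordinates.

\section{Preliminaries}\label{sec:prelims}

Throughout, $n\ge2$. We write $\bar A=[n]\setminus A$, $\one_A$ for the indicator vector of $A$, and $\one=\one_{[n]}$. For $x\in\R^n$ we let $x(A)=\sum_{i\in A}x_i$ and $\{x>t\}=\{i:x_i>t\}$. The standard normal distribution function is $\Phi$.

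\begin{definition}
A function $f:2^{[n]}\to\R$ is \emph{submodular} if
\[
\partial_{ij}f(S):=f(S\cup\{i,j\})-f(S\cup\{i\})-f(S\cup\{j\})+f(S)\le0
\]
for all $S$ and all distinct $i,j\notin S$. It is \emph{symmetric} if $f(A)=f(\bar A)$ for all $A$. For nonnegative $f$ we set $M(f)=\max_A\,(f(A)+f(\bar A))$.
\end{definition}

Thus $M(f)\ge\max f$, and $M(f)=2\max f$ when $f$ is symmetric.

\paragraph{The Lov\'asz extension:}
For $p\in[0,1]^n$ let $L(p)=\int_0^1f(\{p>t\})\,dt$. The \emph{greedy vector} of $f$ has coordinates $v_i=f([i])-f([i-1])$.

\begin{fact}[\cite{Edmonds,Lovasz}]\label{fact:lovasz}
Let $f$ be submodular.
\begin{enumerate}
\item[(a)] $L$ is convex. Hence $\E f(S)\ge L(p)$ for every random set $S$ with $\Pr[i\in S]=p_i$ for all $i$.
\item[(b)] The greedy vector satisfies $f([n])-f(\bar A)\le v(A)\le f(A)-f(\emptyset)$ for every $A$.
\item[(c)] If $f$ has range $[0,1]$, then $|L(p)-L(q)|\le2\|p-q\|_\infty$.
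\end{enumerate}
\end{fact}

Part (c) follows from (b). Indeed, $L$ is continuous and piecewise affine, and its gradients are the greedy vectors for the various orderings of $[n]$. Each of these has $\ell_1$ norm at most $2$.

\paragraph{Influences:}
The \emph{multilinear extension} $F(p)$ is the mean of $f$ on a random set that contains each $i$ independently with probability $p_i$. For $i\ne j$, the derivative $\partial_{ij}F(p)$ is an average of values of $\partial_{ij}f$. If $f$ is submodular, then $-\partial_{ij}F(p)$ is therefore the $\ell_1$ norm of $\partial_{ij}f$ under this distribution, that is, the second-degree influence of the pair. Also $\partial_{ii}F=0$. It follows that $\nabla F(p)\ge\nabla F(q)$ whenever $p\le q$, and that $F$ is concave along nonnegative directions.

\begin{lemma}\label{lem:influence}
Let $f:2^{[n]}\to[0,1]$ be submodular and $0<\kappa\le1/2$.
\begin{enumerate}
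\item[(a)] $\|\nabla F(p)\|_1\le2/\kappa$ for $p\in[\kappa,1-\kappa]^n$.
\item[(b)] If $w\ge0$ and both $p$ and $p+w\one$ lie in $[\kappa,1-\kappa]^n$, then
\[
\int_0^w\sum_{i\ne j}|\partial_{ij}F(p+t\one)|\,dt=\|\nabla F(p)-\nabla F(p+w\one)\|_1\le 4/\kappa .
\]
\item[(c)] $F(q\one)\ge F(\frac12\one)-2|q-\frac12|$ for $q\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $A$, the function $t\mapsto F(p+t\one_A)$ is concave on $[-\kappa,\kappa]$ with values in $[0,1]$. So its derivative at $0$ is at most $1/\kappa$ in absolute value. Applying this to the set of positive coordinates of $\nabla F(p)$ and to its complement gives (a). In (b) all terms have the same sign, so $\sum_{j\neq i}|\partial_{ij}F(p+t\one)|=-\frac{d}{dt}\partial_iF(p+t\one)$. Integrate, sum over $i$, and use (a). For (c), write $q\one$ as a convex combination of $\frac12\one$ and either $\mathbf 0$ or $\one$. The weight of $\frac12\one$ is $1-2|q-\frac12|$, and concavity gives the claim.
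\end{proof}

\paragraph{Codes and counting:}
For $\rho\in(0,1)$, a \emph{$\rho$-code} is a list $c_1,\dots,c_n\in\{-1,1\}^d$ with $|\ip{c_i}{c_j}|\le\rho d$ for $i\ne j$. We always take
\begin{equation}\label{eq:d}
d=\lceil2\rho^{-2}\ln(2n)\rceil .
\end{equation}
The Gilbert--Varshamov greedy algorithm finds such a code in time $2^d\,\mathrm{poly}(n,d)$. Indeed, by Hoeffding's inequality each chosen word excludes at most a fraction $2e^{-\rho^2d/2}\le1/n$ of the cube.

Splitting $z$ into its positive and negative parts shows that
\begin{equation}\label{eq:count}
|\{z\in\Z^d:\|z\|_1\le s\}|\le\binom{2d+s}{s}\le\min\Big\{\big(e(1+\tfrac{s}{2d})\big)^{2d},\ \big(e(1+\tfrac{2d}{s})\big)^{s}\Big\}.
\end{equation}
Finally, a standard Gaussian vector $g\in\R^d$ has $\E e^{2|g_k|}\le2e^2$, so
\begin{equation}\label{eq:tail}
\Pr[\|g\|_1>2d]\le(2e^{-2})^d\le e^{-d}.
\end{equation}

\section{Factor $1/4-\eps$ with polynomially many sets}\label{sec:universal}

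We first show that a Gaussian halfspace has large expected value, and then pass to halfspaces of small integer weight. We include the proof of the following comparison because it shows the role of the second-degree influences.

\begin{lemma}[\cite{Slepian,Muller}]\label{lem:compare}
Let $X,Y$ be centered Gaussian vectors in $\R^n$ with $\E X_i^2=\E Y_i^2>0$ for all $i$ and $\E X_iX_j\le\E Y_iY_j$ for all $i\ne j$. For every submodular $f$ and every $t\in\R$,
\[
\E f(\{X>t\})\ge\E f(\{Y>t\}).
\]
\end{lemma}

\begin{proof}
For $\sigma>0$ let $\phi(r)=\Phi((r-t)/\sigma)$ and $u(x)=F(\phi(x_1),\dots,\phi(x_n))$. The function $u$ is smooth with bounded derivatives. For $i\ne j$ we have $\partial_{ij}u=\phi'(x_i)\phi'(x_j)\,\partial_{ij}F\le0$.

Take $X,Y$ independent and put $W_\lambda=\sqrt\lambda X+\sqrt{1-\lambda}\,Y$. Gaussian integration by parts, which also holds for singular covariance matrices, gives for $0<\lambda<1$
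\begin{align*}
\frac{d}{d\lambda}\E u(W_\lambda)&=\frac12\sum_{i,j}(\E X_iX_j-\E Y_iY_j)\,\E\,\partial_{ij}u(W_\lambda)\\
&=\frac12\sum_{i\ne j}(\E Y_iY_j-\E X_iX_j)\,\E|\partial_{ij}u(W_\lambda)|\ \ge\ 0 .
\end{align*}
Hence $\E u(X)\ge\E u(Y)$. Almost surely no coordinate of $X$ or $Y$ equals $t$. The claim follows by bounded convergence as $\sigma\to0$.
\end{proof}

\begin{lemma}\label{lem:halfspace}
Let $\rho\in[0,1)$, and let $X$ be a centered Gaussian vector with unit variances and $\E X_iX_j\le\rho$ for $i\neq j$. For every nonnegative submodular $f$ and every $t\in\R$,
\[
\E f(\{X>t\})\ge(1-\rho)\,\Phi(t)\Phi(-t)\,M(f).
\]
\end{lemma}

\begin{proof}
Let $A$ attain $M(f)$, and let $U,U'$ be jointly Gaussian standard variables with correlation $\rho$. Put $Y_i=U$ for $i\in A$ and $Y_i=U'$ for $i\notin A$. Every covariance of $Y$ is $1$ or $\rho$, so Lemma~\ref{lem:compare} applies. The set $\{Y>t\}$ equals $A$ when $U>t\ge U'$, and it equals $\bar A$ when $U'>t\ge U$. These events are disjoint and equally likely. Since $f\ge0$,
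\[
\E f(\{X>t\})\ge\Pr[U>t\ge U']\,M(f).
\]
Let $h$ be the indicator of $(t,\infty)$ and $q=\Phi(-t)$. Expanding $h$ in the orthonormal Hermite basis gives $\mathrm{Cov}(h(U),h(U'))=\sum_{k\ge1}\rho^k\hat h_k^2\le\rho\,q(1-q)$. Therefore
\[
\Pr[U>t\ge U']=q(1-q)-\mathrm{Cov}(h(U),h(U'))\ge(1-\rho)\,q(1-q).\qedhere
\]
\end{proof}

We now replace the Gaussian halfspace by the majority of $s$ sampled coordinates of the code. For odd $s$, let $T_s$ be the median of $s$ independent uniform points of $[-1,1]$. Its density is proportional to $(1-t^2)^{(s-1)/2}$, and $\E T_s^2=1/(s+2)$.

\begin{lemma}\label{lem:sample}
For every $d$ and every odd $s$ there is a random $z\in\Z^d$ with $\|z\|_1\le s$ that has the following property. Let $\rho\in[0,1)$, and let $c_1,\dots,c_n\in\{-1,1\}^d$ satisfy $\ip{c_i}{c_j}\le\rho d$ for $i\ne j$. Then every nonnegative submodular $f$ satisfies
\[
\E f(H_z)\ \ge\ \Big((1-\rho)\,\E\big[\Phi(2\sqrt d\,T_s)\,\Phi(-2\sqrt d\,T_s)\big]-e^{-d}\Big)M(f).
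\]
For $s=1$, the vector $z$ is uniform on $\{\pm e_1,\dots,\pm e_d\}$.
\end{lemma}

\begin{proof}
Draw a standard Gaussian $g\in\R^d$, and call it good if $\|g\|_1\le2d$. Given $g$, define a random $\zeta\in\{\pm e_1,\dots,\pm e_d\}$ as follows. If $g$ is good, take $\zeta=\mathrm{sign}(g_k)e_k$ with probability $|g_k|/(2d)$ for each $k$, and with the remaining probability take $\zeta$ uniform. If $g$ is not good, take $\zeta$ uniform. Let $z$ be the sum of $s$ copies of $\zeta$ that are independent given $g$. The law of $z$ is invariant under signed permutations of the coordinates, which proves the last assertion.

Let $X_i=\ip{c_i}{g}/\sqrt d$. The vector $X$ satisfies the hypothesis of Lemma~\ref{lem:halfspace}. Fix a good $g$. Then $\E[\zeta\mid g]=g/(2d)$, so $\ip{c_i}{\zeta}$ is a random sign with mean $\mu_i=X_i/(2\sqrt d)\in[-1,1]$. It equals $+1$ with the probability that a uniform point of $[-1,1]$ lies below $\mu_i$. We have $i\in H_z$ exactly when most of $s$ independent such signs are $+1$. Hence
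\[
\Pr[i\in H_z\mid g]=m(\mu_i),\qquad\text{where } m(r)=\Pr[T_s<r].
\]
The function $m$ is the same for all $i$. It is continuous and strictly increasing on $[-1,1]$, and $m(T_s)$ is uniform on $[0,1]$. By Fact~\ref{fact:lovasz}(a),
\[
\E[f(H_z)\mid g]\ge L(m(\mu_1),\dots,m(\mu_n))=\E_{T_s}f(\{\mu>T_s\})=\E_{T_s}f(\{X>2\sqrt d\,T_s\}).
\]
Now average over $g$, using $0\le f\le M(f)$ and \eqref{eq:tail}. With $T_s$ independent of $X$, we get
\[
\E f(H_z)\ge\E f(\{X>2\sqrt d\,T_s\})-e^{-d}M(f).
\]
It remains to apply Lemma~\ref{lem:halfspace} for each value of $T_s$.
\end{proof}

When $s$ is much larger than $d$, the threshold $2\sqrt d\,T_s$ is close to zero and we obtain the main result.

\begin{theorem}\label{thm:main}
For $\eps\in(0,1/4]$ there is a family $\cF$ of size $n^{O(\eps^{-2}\log(1/\eps))}$, constructible deterministically in time $n^{O(\eps^{-2}\log(1/\eps))}$, such that every nonnegative submodular $f$ satisfies
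\[
\max_{S\in\cF}f(S)\ge\Big(\frac14-\eps\Big)\max_A\big(f(A)+f(\bar A)\big).
\]
\end{theorem}

\begin{proof}
Take an $\eps$-code with $d$ as in \eqref{eq:d}. Let $s$ be the least odd integer that is at least $2d/\eps$, and let $\cF=\cF_s$ as in \eqref{eq:family}. By \eqref{eq:count}, there are $O(1/\eps)^{2d}$ vectors $z$ to enumerate. This gives the bounds on size and time.

For all $t$ we have $\Phi(t)\Phi(-t)=\frac14-(\Phi(t)-\frac12)^2\ge\frac14-\frac{t^2}{2\pi}$. Also $e^{-d}\le1/d\le\eps^2/2\le\eps/8$. So the coefficient of $M(f)$ in Lemma~\ref{lem:sample} is at least
\[
(1-\eps)\Big(\frac14-\frac{2d}{\pi(s+2)}\Big)-e^{-d}\ \ge\ \frac14-\frac\eps4-\frac\eps\pi-\frac\eps8\ \ge\ \frac14-\eps .
\]
Since $H_z$ always belongs to $\cF$, the theorem follows.
\end{proof}

For $s\le d$ the same lemma gives much smaller families.

\begin{theorem}\label{thm:small}
Let $d=\lceil8\ln(2n)\rceil$. For every odd $s\le d$ there is a universal family of size at most $(9d/s)^s$ with factor $\frac1{100}\sqrt{s/d}$. In particular, for fixed $\gamma\in(0,1]$ and large $n$, there is one of size at most $n^\gamma$ with factor $\Omega(\sqrt{\gamma/\log(2/\gamma)})$.
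\end{theorem}

\begin{proof}
Take a $\frac12$-code and the family $\cF_s$. The size bound follows from \eqref{eq:count}. By Chebyshev's inequality, $\Pr[|T_s|\le2/\sqrt s]\ge3/4$. The density of $|T_s|$ is non-increasing, so
\[
\Pr\Big[|T_s|\le\frac1{2\sqrt d}\Big]\ge\frac34\cdot\frac{1/(2\sqrt d)}{2/\sqrt s}=\frac3{16}\sqrt{s/d}.
\]
For $|t|\le1$ we have $\Phi(t)\Phi(-t)\ge\Phi(1)\Phi(-1)>1/8$. Hence, whenever $\rho=1/2$, $s\le d$ and $d\ge12$, Lemma~\ref{lem:sample} gives
\begin{equation}\label{eq:small}
\E f(H_z)\ge\Big(\frac3{256}\sqrt{s/d}-e^{-d}\Big)M(f)\ge\frac1{100}\sqrt{s/d}\;M(f).
\end{equation}
Our $d$ is at least $12$, so this proves the first claim. For the second, let $\alpha=c\gamma/\log(2/\gamma)$ for a small absolute constant $c>0$, and let $s$ be the largest odd integer that is at most $\alpha d$. Then $\ln|\cF_s|\le\alpha d\ln(9/\alpha)\le\gamma\ln n$.
\end{proof}

\section{Seed length $O(\log n)$ for bounded submodular functions}\label{sec:prg}

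In this section $f:2^{[n]}\to[0,1]$ is submodular, and we approximate its mean $F(\frac12\one)$ from both sides. Fix $\tau\in(0,1/2]$ and a $(\tau^2/2)$-code, so that $d=\lceil8\tau^{-4}\ln(2n)\rceil$. Let $C$ be the $n\times d$ matrix with rows $c_i/\sqrt d$. Let $g\in\R^d$ and $Z\in\R$ be independent standard Gaussians. For $x\in\R^n$ define
\[
\Psi(x)=\E_Z f(\{x>\tau Z\})=L\big(\Phi(x_1/\tau),\dots,\Phi(x_n/\tau)\big).
\]
The common random threshold serves two purposes. It makes all covariances nonnegative, and it makes $\Psi$ nearly convex.

\begin{lemma}\label{lem:gauss}
For $1\le\lambda\le\sqrt2$ we have $F(\frac12\one)-2\tau\le\E\Psi(\lambda Cg)\le F(\frac12\one)$.
\end{lemma}

\begin{proof}
We have $\E\Psi(\lambda Cg)=\E f(\{W>0\})$ for $W=\lambda Cg-\tau Z\one$. The variances of $W$ equal $\lambda^2+\tau^2$. Its covariances $\lambda^2\ip{c_i}{c_j}/d+\tau^2$ lie in $[0,2\tau^2]$. Comparing $W$ with a vector of independent coordinates in Lemma~\ref{lem:compare} gives the upper bound.

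For the lower bound, compare $W$ with $W'=\sqrt{\lambda^2-\tau^2}\,g'+\sqrt2\,\tau Z\one$, where $g'\in\R^n$ is an independent standard Gaussian. This vector has the same variances, and all its covariances equal $2\tau^2$. Given $Z$, its coordinates are independent, and each is positive with probability $q=\Phi(\sqrt2\,\tau Z/\sqrt{\lambda^2-\tau^2})$. Since $\lambda^2-\tau^2\ge3/4$, we have $|q-\frac12|\le\tau|Z|$. By Lemmas~\ref{lem:compare} and~\ref{lem:influence}(c),
\[
\E f(\{W>0\})\ge\E F(q\one)\ge F(\tfrac12\one)-2\tau\,\E|Z|\ge F(\tfrac12\one)-2\tau.\qedhere
\]
\end{proof}

The next lemma assumes nothing about the joint distribution of the noise.

\begin{lemma}\label{lem:noise}
Let $x\in\R^n$, and let $\Delta$ be a random vector with $\E\Delta_i=0$ and $\E\Delta_i^2\le\nu$ for all $i$. Then $\E\Psi(x+\Delta)\ge\Psi(x)-\nu/(4\tau^2)$.
\end{lemma}

\begin{proof}
Let $p_i=\E\,\Phi((x_i+\Delta_i)/\tau)$. Since $|\Phi''|\le1/4$, Taylor's theorem gives $|p_i-\Phi(x_i/\tau)|\le\nu/(8\tau^2)$. By parts (a) and (c) of Fact~\ref{fact:lovasz}, $\E\Psi(x+\Delta)\ge L(p)\ge\Psi(x)-\nu/(4\tau^2)$.
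\end{proof}

Let $\delta=\tau^2$. Obtain $\xi$ from $g$ by rounding each coordinate independently to one of the two adjacent multiples of $\delta$, in such a way that $\E[\xi\mid g]=g$.

\begin{lemma}\label{lem:grid}
$|\E\Psi(C\xi)-F(\frac12\one)|\le3\tau$.
\end{lemma}

\begin{proof}
Given $g$, the coordinates of $\xi-g$ are independent and centered, with variance at most $\delta^2$. The rows of $C$ are unit vectors, so Lemma~\ref{lem:noise} applies to $x=Cg$ and $\Delta=C(\xi-g)$ with $\nu=\delta^2$. Together with Lemma~\ref{lem:gauss} this gives
\[
\E\Psi(C\xi)\ge\E\Psi(Cg)-\tau^2/4\ge F(\tfrac12\one)-3\tau .
\]

For the other direction we add centered noise to $\xi$ so that it becomes Gaussian again. Given $(g,\xi)$, draw independent signs $\sigma_k$ with means $(\xi_k-g_k)/\delta\in[-1,1]$. Let $g''\in\R^d$ be a fresh standard Gaussian, and put
\[
\tilde g_k=g_k+\delta\sqrt{\pi/2}\;\sigma_k|g''_k| .
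\]
Given $g$ alone, the signs $\sigma_k$ are independent and uniform. So $(\sigma_k|g_k''|)_k$ is a standard Gaussian vector independent of $g$. Thus $\tilde g$ has the law of $\lambda g$, where $\lambda^2=1+\pi\delta^2/2\le2$.

Given $(g,\xi)$, the coordinates $\tilde g_k$ are independent. They have means $\xi_k$, because $\E|g_k''|=\sqrt{2/\pi}$, and variances at most $\pi\delta^2/2\le2\delta^2$. Apply Lemma~\ref{lem:noise} to $x=C\xi$ and $\Delta=C(\tilde g-\xi)$, and then Lemma~\ref{lem:gauss}. We obtain
\[
\E\Psi(C\xi)\le\E\Psi(C\tilde g)+\tau^2/2\le F(\tfrac12\one)+\tau^2/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
Take $\tau=1/\lceil6/\eps\rceil$ and $S=\{C\xi>\tau Z\}$. The law of $S$ does not depend on $f$, and $\E f(S)=\E\Psi(C\xi)$. By \eqref{eq:tail}, with probability at least $1-e^{-d}\ge1-\tau$ we have $\|\xi\|_1\le3d$. In that case $\xi/\delta$ is an integer vector of $\ell_1$ norm at most $3d/\delta$. For each $\xi$ there are at most $n+1$ possible sets $S$. By \eqref{eq:count}, the number of pairs $(\xi,S)$ with $\|\xi\|_1\le3d$ is
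\[
N\le(n+1)\cdot O(1/\delta)^{2d}=n^{O(\eps^{-4}\log(1/\eps))}.
\]

Choose $\ell$ with $N/\tau\le2^\ell<2N/\tau$. The probability of each pair is a product of $d+1$ one-dimensional Gaussian integrals. In time $\mathrm{poly}(2^\ell,n,d)$ we can therefore compute a nonnegative multiple of $2^{-\ell}$ that underestimates it by at most $2\cdot2^{-\ell}$. Give each pair this weight, and give the remaining weight to $\emptyset$. The result is the uniform distribution on a multiset $\cD$ of size $2^\ell$. Its total variation distance from the law of $S$ is at most $\tau+2N2^{-\ell}\le3\tau$. By Lemma~\ref{lem:grid}, the total error is at most $6\tau\le\eps$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Pairwise Independent Distributions}

A logarithmic number of samples from a pairwise independent distribution is likely to form a good code, so the case $s=1$ of Lemma~\ref{lem:sample} applies.

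\begin{proof}[Proof of Theorem~\ref{thm:pairwise}]
Let $d=\lceil16\ln n\rceil\ge12$, and draw independent copies $S_1,\dots,S_d$ of $S$. Let the $k$-th coordinate of $c_i$ be $1$ if $i\in S_k$ and $-1$ otherwise. For $i\ne j$, the product $\ip{c_i}{c_j}$ is a sum of $d$ independent uniform signs. It exceeds $d/2$ with probability at most $e^{-d/8}\le n^{-2}$. So with probability at least $1/2$, the hypothesis of Lemma~\ref{lem:sample} holds with $\rho=1/2$.

We have $H_{e_k}=S_k$ and $H_{-e_k}=\bar S_k$. On this event, \eqref{eq:small} with $s=1$ therefore reads
\[
\frac1{2d}\sum_{k=1}^d\big(f(S_k)+f(\bar S_k)\big)\ge\frac{M(f)}{100\sqrt d}.
\]
The left side is always nonnegative. Taking expectations gives $\E[f(S)+f(\bar S)]\ge M(f)/(100\sqrt d)$.
\end{proof}

\subsection{Deterministic Maximization in a Constant Number of Rounds}

We first extend Theorem~\ref{thm:prg} to other product distributions.

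\begin{lemma}\label{lem:values}
For $\beta,\kappa\in(0,1/4]$ one can construct a multiset $\mathcal V\subseteq[0,1]^n$ of size $n^{\mathrm{poly}(1/\beta,1/\kappa)}$ with the following property. For every submodular $f:2^{[n]}\to[0,1]$, the function
\[
\tilde F(p)=\E_{u\sim\mathcal V}f(\{i:u_i<p_i\})
\]
satisfies $|\tilde F(p)-F(p)|\le\beta$ for all $p\in[\kappa,1-\kappa]^n$.
\end{lemma}

\begin{proof}
Let $k=\lceil\log_2(8/(\beta\kappa))\rceil$ and $u=\sum_{l=1}^k2^{-l}\one_{S_l}$. Here $S_1,\dots,S_k$ are independent samples from the multiset of Theorem~\ref{thm:prg} with error $\beta/(2k)$. If all sets except $S_l$ are fixed, then $\{i:u_i<p_i\}=P\cup(Q\setminus S_l)$ for some fixed disjoint $P,Q$. The value of $f$ on this set is a submodular function of $S_l$. So we may replace the $S_l$ by uniformly random sets one at a time, with total error at most $\beta/2$.

After these replacements the expectation is $F(p')$, where $p'_i=\lceil2^kp_i\rceil/2^k$. Both $p$ and $p'$ lie in $[\kappa/2,1-\kappa/2]^n$. Lemma~\ref{lem:influence}(a) gives $|F(p')-F(p)|\le2^{-k}\cdot4/\kappa\le\beta/2$.
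\end{proof}

We also need gradients with small $\ell_1$ error. Estimating each coordinate separately would multiply the error by $n$. We avoid this by averaging $F$ along the diagonal, where Lemma~\ref{lem:influence}(b) bounds the total second-degree influence. Define
\[
G(p)=\frac1{2\kappa}\int_{-\kappa}^{\kappa}F(p+t\one)\,dt\qquad\text{for } p\in[2\kappa,1-2\kappa]^n .
\]
Like $F$, the function $G$ has a non-increasing gradient. By concavity along $\one$, we have $G\le F$.

\begin{lemma}\label{lem:gradient}
Let $f:2^{[n]}\to[0,1]$ be submodular, $\kappa\in(0,1/4]$ and $p\in[2\kappa,1-2\kappa]^n$. With one round of $n^{\mathrm{poly}(1/\kappa)}$ queries one can deterministically compute $\tilde a$ such that $\|\tilde a-\nabla G(p)\|_1\le2\kappa$. The vector $\tilde a$ is a linear function of the answers.
\end{lemma}

\begin{proof}
Let $K=\lceil8/\kappa^2\rceil$, $w=2\kappa/K$ and $\beta=\kappa^2/(2K)$, and take $\tilde F$ from Lemma~\ref{lem:values}. For $0\le j\le K$ let $p^j=p+(jw-\kappa)\one$. For $j<K$, the set function $A\mapsto\tilde F(p^j+w\one_A)$ is an average of functions of the form $f(P\cup(Q\cap A))$, so it is submodular. Let $v^j$ be its greedy vector, and output $\tilde a=\frac1{2\kappa}\sum_{j<K}v^j$. All the queries are determined by $p$.

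By Fact~\ref{fact:lovasz}(b), Lemma~\ref{lem:values} and concavity along $\one_A$, every $A$ satisfies
\begin{align*}
v^j(A)&\le F(p^j+w\one_A)-F(p^j)+2\beta\le w\ip{\nabla F(p^j)}{\one_A}+2\beta,\\
v^j(A)&\ge F(p^{j+1})-F(p^{j+1}-w\one_A)-2\beta\ge w\ip{\nabla F(p^{j+1})}{\one_A}-2\beta .
\end{align*}
The vector $I^j=\int_0^w\nabla F(p^j+t\one)\,dt$ lies coordinatewise between $w\nabla F(p^{j+1})$ and $w\nabla F(p^j)$. Hence
\[
|v^j(A)-I^j(A)|\le2\beta+w\|\nabla F(p^j)-\nabla F(p^{j+1})\|_1 .
\]
We have $\nabla G(p)=\frac1{2\kappa}\sum_{j<K}I^j$. By Lemma~\ref{lem:influence}(b), the norms on the right sum to at most $4/\kappa$. Thus
\[
|\ip{\tilde a-\nabla G(p)}{\one_A}|\le\frac{\beta K}{\kappa}+\frac4{K\kappa}\le\kappa .
\]
Apply this to the set of positive coordinates of $\tilde a-\nabla G(p)$ and to its complement.
\end{proof}

We can now run a parallel double greedy algorithm in the manner of \cite{BFNS,CFK}.

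\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Let $\eta=1/(2\lceil3/\eps\rceil)$ and $\kappa=\eta/2$. For each $\theta\in\{\eta,2\eta,\dots,1/2\}$ in parallel, start from $x=\theta\one$ and $y=(1-\theta)\one$, and repeat the following step until $x=y$. Use Lemma~\ref{lem:gradient} to compute estimates $\tilde a$ of $a=\nabla G(x)$ and $\tilde b$ of $b=-\nabla G(y)$. Set
\[
r_i=\begin{cases}1&\text{if }\tilde b_i\le0,\\ 0&\text{if }\tilde a_i\le0<\tilde b_i,\\ \tilde a_i/(\tilde a_i+\tilde b_i)&\text{otherwise,}\end{cases}
\qquad x\leftarrow x+\eta r,\qquad y\leftarrow y-\eta(\one-r).
\]
Each step decreases $y-x$ by $\eta\one$, so there are at most $1/\eta$ steps. Finally, query all the sets that define $\tilde F(x)$ in Lemma~\ref{lem:values} with $\beta=\eta$, and return the best set seen. This takes $O(1/\eps)$ rounds and $n^{\mathrm{poly}(1/\eps)}$ queries.

The algorithm is invariant under positive scaling of $f$, so assume that $\max f=f(A)=1$. Let $o$ agree with $y$ on $A$ and with $x$ on $\bar A$. We track the potential $\Lambda=G(x)+G(y)+2G(o)$.

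\emph{The starting point.} The function $h(\theta)=G(\theta\one)+G((1-\theta)\one)$ is nonnegative and concave on $[\eta,1/2]$. It has $h'(1/2)=0$, so it is non-decreasing. Consider the run with the least $\theta$ in our list for which $h'(\theta)\le4$. Then $h(\theta)\ge4(\theta-2\eta)$. This is trivial if $\theta\le2\eta$, and otherwise it holds because $h'>4$ on $[\eta,\theta-\eta]$.

The function $F(\alpha\one_A+\alpha'\one_{\bar A})$ is nonnegative and concave in each of $\alpha,\alpha'$, so it is at least $\alpha(1-\alpha')f(A)$. At the start this gives $F(o+t\one)\ge(1-\theta)^2-t^2\ge1-2\theta$ for $|t|\le\kappa$. So initially
\[
\Lambda\ge4(\theta-2\eta)+2(1-2\theta)=2-8\eta .
\]

\emph{One step.} Use primes for values after the step. Since $\nabla G$ is non-increasing, we have $a+b\ge0$, $a'\le a$ and $b'\le b$. For the same reason, $-b\le\nabla G\le a$ on the segment from $o$ to $o'$. Hence
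\begin{gather*}
G(x')-G(x)\ge\eta\ip{r}{a'},\qquad G(y')-G(y)\ge\eta\ip{\one-r}{b'},\\
G(o')-G(o)\ge-\eta\sum_i\max\{r_ib_i,(1-r_i)a_i\}.
\end{gather*}
Let $\Gamma=\sum_i(a_i+b_i)$. For scalars $r,a,b$, let $q(r,a,b)=ra+(1-r)b-2\max\{rb,(1-r)a\}$. The three bounds give
\[
\Lambda'-\Lambda\ge\eta\sum_iq(r_i,a_i,b_i)-\eta(\Gamma-\Gamma').
\]
Let $\omega_i=|\tilde a_i-a_i|+|\tilde b_i-b_i|$, so that $\sum_i\omega_i\le2\eta$. In the three cases defining $r_i$, the value $q(r_i,\tilde a_i,\tilde b_i)$ equals $\tilde a_i$, $\tilde b_i$ and $(\tilde a_i-\tilde b_i)^2/(\tilde a_i+\tilde b_i)$, respectively. The last two are nonnegative, and in the first case $\tilde a_i\ge\tilde a_i+\tilde b_i\ge-\omega_i$. Replacing $(\tilde a_i,\tilde b_i)$ by $(a_i,b_i)$ changes $q$ by at most $3\omega_i$. Therefore $q(r_i,a_i,b_i)\ge-4\omega_i$, and
\[
\Lambda'-\Lambda\ge-8\eta^2-\eta(\Gamma-\Gamma').
\]

\emph{The end.} Initially $\Gamma=h'(\theta)\le4$, and finally $\Gamma=0$. Summing over the steps, the final point satisfies $4G(x)=\Lambda\ge2-20\eta$. The returned set has value at least
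\[
\tilde F(x)\ge F(x)-\eta\ge G(x)-\eta\ge\tfrac12-6\eta\ge\tfrac12-\eps.\qedhere
\]
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Universal Families}

The constants in Theorem~\ref{thm:main} cannot be improved. The argument is from \cite{FMV}, and we recall it for completeness.

\begin{theorem}[\cite{FMV}]
For even $n$, a family of $N\ge2$ sets has factor at most $1/4+O(\sqrt{(\log N)/n})$. On symmetric functions its factor is at most $1/2+O((\log N)/n)$.
\end{theorem}

\begin{proof}
Form $A$ by choosing one element at random from each pair $\{2k-1,2k\}$. For a set $S$ let $a=2|S\cap A|/n$ and $b=2|S\cap\bar A|/n$. Hoeffding's inequality gives $\Pr[|a-b|>\gamma]\le2e^{-\gamma^2n/4}$. So for some $A$, every member of the family has $|a-b|=O(\sqrt{(\log N)/n})$.

The directed cut function $a(1-b)$ has maximum $1$ and is bounded by $(1+a-b)^2/4$. The undirected cut function $a(1-b)+b(1-a)$ has maximum $1$ and is bounded by $\frac12+\frac12(a-b)^2$.
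\end{proof}

\subsection{Random Sample Spaces}

Finally, we show that independent sampling cannot prove Theorem~\ref{thm:prg}. As in the learning lower bound of \cite{FV}, we hide a perturbation inside a function whose second derivatives leave room for it.

\begin{theorem}\label{thm:random}
Let $\cD$ consist of $N\le e^{n/500}$ independent uniformly random sets. For large $n$, with probability at least $1-e^{-n/1000}$, some submodular $f:2^{[n]}\to[0,1]$ has $|\E_{S\sim\cD}f(S)-F(\frac12\one)|>1/20$.
\end{theorem}

\begin{proof}
Identify sets with vectors in $\{-1,1\}^n$, and let $\sigma^1,\dots,\sigma^N$ be the sample. With probability at least $1-N^2e^{-n/200}\ge1-e^{-n/1000}$, we have $\ip{\sigma^l}{\sigma^{l'}}\le n/10$ for all $l\ne l'$. Assume this, and for $x\in[-1,1]^n$ define
\[
P(x)=\sum_{l=1}^N\Big(\max\Big\{0,\frac{\ip{\sigma^l}{x}}n-0.6\Big\}\Big)^2,\qquad Q(x)=1-\Big(\frac{\ip{\one}{x}}n\Big)^2 .
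\]
Since $\|\sigma^l+\sigma^{l'}\|_1\le1.1n$, at each $x$ at most one $l$ has $\ip{\sigma^l}{x}\ge0.6n$. So $0\le P\le0.16$. Moreover, $P$ is continuously differentiable and piecewise quadratic, with second partial derivatives at most $2/n^2$ in absolute value. Integrating over a two-dimensional face shows that the discrete derivatives satisfy $|\partial_{ij}P|\le8/n^2$. Since $\partial_{ij}Q=-8/n^2$, both $Q$ and $Q+P$ are submodular, with values in $[0,1.16]$.

The function $P$ equals $0.16$ on the sample, while its mean over the cube is at most $0.16Ne^{-0.18n}<0.01$. So the sample has error at least $0.075$ on $Q$ or on $Q+P$. Dividing that function by $1.16$ proves the theorem.
\end{proof}

\end{document}
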